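\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bff}{\mathbf f}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}

\begin{document}

\title{Shifted convolution sums for $GL(4)\times GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1(m)$ be the Hecke eigenvalues of a cusp form $\pi_1$ for $SL(4,\Z)$, and let $\lambda_2(m)$ be those of a Maass or holomorphic cusp form $\pi_2$ for $SL(2,\Z)$. We show that there is an absolute constant $\delta>0$ such that
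$$
\sum_{m=1}^\infty\lambda_1(m)\lambda_2(m+h)V\left(\frac mX\right)\ll_{\pi_1,\pi_2,V}X^{1-\delta}
$$
for every individual shift $1\le|h|\le X/2$.
\end{abstract}

\subjclass{11F30, 11F55, 11F66}
\keywords{Cusp forms, shifted convolution sum, circle method, Shalika coefficients}

\maketitle

\section{Introduction}

Sums of the shape
$$
D_h(X)=\sum_{m=1}^\infty\lambda_1(m)\lambda_2(m+h)V\left(\frac mX\right),
$$
where the $\lambda_i$ are Hecke eigenvalues of cusp forms $\pi_i$, govern the off-diagonal terms in moments of $L$-functions. Here $V$ is a fixed smooth function supported in $[1,2]$. Rankin--Selberg theory gives $D_h(X)\ll X$, and the applications require a saving of a power of $X$. For two $GL(2)$ forms this is classical (see \cite{BH}, \cite{DFI}, \cite{J}). For $GL(3)\times GL(2)$ it was achieved by Munshi \cite{M1}, following work of Pitt \cite{P} on the ternary divisor function. Xi \cite{X} improved the exponent, and the case where $\lambda_2$ is the divisor function is treated in \cite{BL} and \cite{HL}.

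Beyond $GL(3)$, as far as we know, only logarithmic savings have been obtained (see Jiang and L\"u \cite{JL}). The difficulty is already visible for $GL(4)$. The circle method uses moduli of size $X^{1/2}$, and for these the Voronoi formula returns a sum of the original length $X$. However one factors the moduli, the diagonal term in Cauchy's inequality then reproduces the trivial bound. The same threshold occurs for the first moment of twists of a $GL(4)$ form \cite{RY} and for the eighth moment of Dirichlet $L$-functions \cite{CLMR}. The savings there are logarithmic, as they are in Walsh's work \cite{Wa} on correlations of divisor functions. We prove a power saving.

\begin{theorem}
There is an absolute constant $\delta>0$ with the following property. Let $\pi_1$ and $\pi_2$ be cuspidal automorphic representations of $PGL(4)$ and $PGL(2)$ over $\mathbb Q$, unramified at every prime. Then for $1\le|h|\le X/2$ we have
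$$
D_h(X)\ll_{\pi_1,\pi_2,V}X^{1-\delta}.
$$
\end{theorem}

Nothing is assumed at the infinite place, and the Ramanujan conjecture is not used. Thus $\pi_1$ may be any Hecke--Maass cusp form for $SL(4,\Z)$. By \cite{R} and \cite{KS}, $\lambda_1$ may also be the sequence of coefficients of $L(s,f\times g)$ or $L(s,\mathrm{sym}^3f)$, for distinct Hecke cusp forms $f,g$ of level one. The constant $\delta$ is very small and we do not compute it.

The proof runs the circle method on a two-dimensional torus, where denominators $r$ of size about $X^{1/3}$ suffice (Section~\ref{circle}). In place of the Voronoi formula we use the Fourier coefficients of $\pi_1$ along the parabolic subgroup of type $(2,2)$, which are automorphic on $SL(2)$ (Section~\ref{dual}). This alone leads back to the threshold. To get past it we detect the equation $n=m+h$ modulo an auxiliary prime $p$, \emph{and let $p$ vary}. A wrong shift survives the congruence for very few $p$, and so we can afford fewer fractions than are needed to cover the torus. As a result the dual sum exceeds the modulus only by a factor $p^{9/10}$, while the congruence confines it to a subspace of relative dimension $1/p$. These subspaces are determined by $\pi_2$, and in Section~\ref{final} we show that they behave like independent random subspaces. That argument requires the dual sum to be spread out. We prove this in Section~\ref{spread} by taking $r$ to have many prime factors.

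The use of factorizable moduli in an overlapping circle method is due to Munshi \cite{M1}, building on Jutila \cite{J}. The auxiliary congruence is a form of Munshi's conductor lowering \cite{M2}. The $(2,2)$ coefficients and the exchange of roots come from Jacquet and Shalika \cite{JS} (see also \cite{GRS}), and our use of mixing to estimate periods follows Venkatesh \cite{V}. Section~\ref{spread} depends on the recent Szemer\'edi--Trotter theorem over $\mathbb F_q$ of Lewko \cite{L} and of Miao and Xie \cite{MX}.

\section{Preliminaries}

\subsection{Notation and parameters}
We put $G=SL(2,\R)$ and $\Gamma=SL(2,\Z)$, and embed $GL(2)$ and $GL(3)$ in the top left corner of $GL(4)$. The matrix units are $E_{ij}$, and $u_{ij}(x)=1+xE_{ij}$. In $G$ we write $n=u_{12}$, $\bar n=u_{21}$ and $a(y)=\diag(y^{1/2},y^{-1/2})$. Let $k_u\in G$ be the matrix with orthogonal rows and bottom row $u$. Every $g\in G$ is uniquely $n(\alpha)k_u$. We write $\alpha=\alpha(g)$ and take $dg=d\alpha\,du$. Tori and compact unipotent quotients carry their probability measures, and $\E$ denotes an average. A quantity is negligible if it is $O(X^{-B})$ for any prescribed $B$.

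Fix a large absolute integer $a_0$, and then an integer $n_0$ which is large in terms of $a_0$. Define $P,Q,S,R$ by
$$
Q=P^{a_0},\qquad S=Q^{10},\qquad R=Q^{n_0}S,\qquad X=R^3P^{7/2}.
$$
The letter $p$ denotes a prime in $[P,2P]$ not dividing $h$. The exponent in $p^{O(1)}$ is always absolute, and independent of $a_0$ and $n_0$.

\subsection{Preliminaries on $SL(4,\Z)$ forms}
Write $A(m,l)$ for the Fourier coefficient $A(|m|,l,1)$ of $\pi_1$, so that $\lambda_1(m)=A(m,1)$. Put $\vartheta=\frac12-\frac1{17}$, the bound of \cite{LRS} towards the Ramanujan conjecture, and $\sigma=\frac1{20}$. We have
\begin{equation}\label{rs}
\sum_{ml^2\le x}|A(m,l)|^2\ll x,\qquad \sum_{m,l\ge1}\frac{|A(m,l)|^2}{m^{1+\varepsilon}l^{2-\sigma}}<\infty .
\end{equation}
The first estimate is Rankin--Selberg theory. For the second, let $\mu_q\le q^\vartheta$ be the largest modulus of a Satake parameter at $q$. The Euler factor is $1+|A(q,1)|^2q^{-1-\varepsilon}+O(\mu_q^4q^{\sigma-2})$, and
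$\mu_q^4\ll 1+q^{2\vartheta}|A(q,1)|^2+|A(1,q)|^2$.
Convergence follows from Rankin--Selberg theory for $\pi_1$ and for Kim's exterior square lift \cite{K}.

For a smooth vector $v$ of $\pi_{1,\infty}$ let $W_v$ be its Whittaker function. We write $\cS(v)$ for a Sobolev norm, whose order may increase from line to line but does not depend on $X$. The standard gauge estimate \cite[\S15.2]{W}, with \cite{LRS}, gives for $k\in O(4)$
\begin{equation}\label{gauge}
W_v\big(\diag(y_1y_2y_3,y_2y_3,y_3,1)k\big)\ll_B\cS(v)\prod_i|y_i|^{1+\sigma}(1+|y_i|)^{-B}.
\end{equation}
By \cite[Proposition 5]{Ja}, every smooth Whittaker function on $GL(3,\R)$ with compact support modulo the unipotent subgroup is the restriction of some $W_v$. The vector $v$ depends continuously on it, by the closed graph theorem. The same therefore holds for $GL(2,\R)$.

Let $K(p)\subset GL(4,\Z_p)$ be the principal congruence subgroup, and let $\cV_1$ be the dual of $\pi_{1,p}^{K(p)}$. It carries a unitary representation $\rho$ of $GL(4,\mathbb F_p)$, of dimension $\asymp p^6$. Let $\bphi(g)=\bphi^v(g)\in\cV_1$ be the functional which sends $w$ to the value at $g\in GL(4,\R)$ of the cusp form with components $v$ at infinity, $w$ at $p$, and the spherical vector elsewhere. Then $\bphi(\gamma g)=\rho(\gamma)\bphi(g)$ for $\gamma\in GL(4,\Z)$, and
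\begin{equation}\label{norms}
\int_{SL(4,\Z)\backslash SL(4,\R)}\|\bphi\|^2\ll p^6\cS(v)^2,\qquad \sup\|\bphi\|\ll p^{O(1)}\cS(v).
\end{equation}
The second bound is the Sobolev inequality for cusp forms \cite[\S2.4]{MV}.

\begin{lemma}\label{whittaker}
For $m\ne0$ and $l\ge1$, the Fourier coefficient of $\bphi$ along the upper unipotent group, with character $e((mu_{12}+lu_{23}+u_{34})/p)$, is
$$
|m|^{-3/2}l^{-2}\,W_v\big(\diag(ml/p^3,l/p^2,1/p,1)g\big)\,\mathbf A(m,l),
$$
where $\sum\|\mathbf A(m,l)\|^2|m|^{-1-\varepsilon}l^{\sigma-2}\ll p^{O(1)}$. There are a unit vector $\mathbf e\in\cV_1$ and a number $c_p\gg1$ such that for $p\nmid ml$
$$
\mathbf A(m,l)=c_p\,p^5A(m,l)\,\mathbf e_{m,l},\qquad \mathbf e_{m,l}=\rho(\diag(ml,l,1,1))^{-1}\mathbf e.
$$
\end{lemma}

The Whittaker function factors over the places, so only the place $p$ needs discussion. Put $t=\diag(p^{-3},p^{-2},p^{-1},1)$. By Bernstein's theorem \cite{B}, $\|w\|^2$ is proportional to $\int_{U\backslash GL(3,\mathbb Q_p)}|W_w|^2$, and the spherical vector shows that the constant is $\asymp1$. In the induced model, the open Bruhat cell supports a nonzero $K(p)$-fixed vector $w$ on which $U(\Z_p)$ acts by $u\mapsto\psi(tut^{-1})$. Using this for the fourth, third and second columns in turn, we see that on $GL(3)$ the function $W_w$ is supported on $UtK(p)$. This set has measure $\asymp p^{-10}$. So the functional $w\mapsto W_w(t)$ has norm $\gg p^5$, and we call it $c_pp^5\mathbf e$.

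For the upper bound let $d_1=\diag(p,1,1,1)$ and $d_2=\diag(p,p,1,1)$, and let $\mathsf U$ be the compression of $d_2$ to the $K(p)$-fixed vectors. The same integral gives
$$
W_w(td_1^id_2^j)=W_{\mathsf U^jw}(td_1^i)\ll p^{O(1)-i}\|\mathsf U^jw\|.
$$
The contraction $\mathsf U$ commutes with $GL(2,\mathbb F_p)^2$. It factors through the vectors fixed by the $(2,2)$ unipotent radical, where that group acts with bounded multiplicities. Its nonzero eigenvalues are exponents of the Jacquet module \cite[\S4]{C}, of modulus at most $p^{2\vartheta-2}$. Hence $\|\mathsf U^j\|\ll(p(j+1))^{O(1)}p^{(2\vartheta-2)j}$, and with \eqref{rs} the lemma follows.

\subsection{Preliminaries on $SL(2,\Z)$ forms}
Let
$$
f(g)=\sum_{n\ne0}\lambda_2(|n|)|n|^{-1/2}W_f(\diag(n,1)g)
$$
be a smooth vector of $\pi_2$, scaled so that $|f|\le1/2$. Let $\cV_2$ be the space of functions of mean zero on the $p+1$ cosets $\Gamma\beta$ of integral matrices of determinant $p$, each coset having mass $1/p$. This is an irreducible representation of $SL(2,\mathbb F_p)$ of dimension $p$, which we also denote by $\rho$. Let $\bff(g)$ be the projection of $\beta\mapsto f(\beta g)$ to $\cV_2$. Then $\bff(\gamma g)=\rho(\gamma)\bff(g)$ and $\|\bff\|\le1$. By Schur's lemma we have the operator inequality
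\begin{equation}\label{schur}
\E_{g\in\Gamma(p)\backslash G}\ \bff(g)\bff(g)^*\le 1/p.
\end{equation}
For $p\nmid\nu$ let $\mathbf e'_\nu$ take the value $e(\nu b/p)$ at $\left(\begin{smallmatrix}1&b\\0&p\end{smallmatrix}\right)$, and $0$ at the remaining coset. These vectors are orthonormal, and
\begin{equation}\label{fexp}
\langle\bff(g),\mathbf e'_\nu\rangle=\sum_{n\equiv\nu\,(p)}\lambda_2(|n|)|n|^{-1/2}W_f(\diag(n/p,1)g).
\end{equation}

\subsection{Equidistribution}
Let $d=2$ or $4$, and let $\varphi$ be a function on $\Gamma(M)\backslash SL(d,\R)$ which is bounded by $1$ and $1$-Lipschitz for a left invariant metric. If $\E\varphi=0$, its matrix coefficients are $O(\|g\|^{-\eta})$ for an absolute $\eta>0$, by the theorems of Selberg and Kazhdan. Let $N$ be a unipotent radical of type $(d/2,d/2)$, let $\mathbf m$ lie in the Levi subgroup, and let $a_Y$ be central in it with $a_Y^{-1}(1+z)a_Y=1+Yz$. Margulis' thickening argument \cite[\S2.4]{KM} gives, with a smaller $\eta$,
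\begin{equation}\label{equi}
\int_{N(M\Z)\backslash N(\R)}\varphi(z\mathbf ma_Y)\,dz=\E\varphi+O\big((M\|\mathbf m\|)^{O(1)}Y^{-\eta}\big).
\end{equation}
We shall need a quantitative form of Furstenberg's weak mixing along progressions \cite{F}. Put $g_y=n(y)a(1/Y)\in\Gamma(M)\backslash G$.

\begin{lemma}\label{multi}
Let $2\le M\le L$. Let $y$ be uniform in $\R/M\Z$, and let $\omega$ be independent and uniform in the finite subgroup generated by a rational $\omega_0$ with $1/L\le Y\omega_0\le L$. Let $i_1,\dots,i_k\in[-L,L]$ be distinct integers, and let $\varphi_1,\dots,\varphi_k$ be $L$-Lipschitz and bounded by $1$. Then for some $\eta_k>0$
$$
\E\prod_\nu\varphi_\nu(g_{y+i_\nu\omega})=\prod_\nu\E\varphi_\nu+O_k\big(L^{O_k(1)}Y^{-\eta_k}\big).
$$
\end{lemma}

The case $k=1$ is \eqref{equi}. For $k\ge2$ we may suppose by induction that $\E\varphi_1=0$. Replace $(y,\omega)$ by $(y-i_kb\omega_0,\omega+b\omega_0)$ and average over $1\le b\le B$. This fixes the last factor, and multiplies the argument of $\varphi_\nu$ on the right by $n((i_\nu-i_k)bY\omega_0)$. Cauchy's inequality removes $\varphi_k$, and we apply the induction hypothesis to each pair $b,b'$. The main terms contain a matrix coefficient of $\varphi_1$. So the square of our average is $\ll L^{O_k(1)}(B^{-\eta}+B^{O_k(1)}Y^{-\eta_{k-1}})$, and we take $B$ to be a small power of $Y$.

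\subsection{Two further tools}
Lewko \cite[Theorem 1]{L} proves that, for $q$ prime, $n$ points and $L$ lines in $\mathbb F_q^2$ have at most $3(nL)^{2/3}+n+L+nL/q$ incidences. So for $\nu\ge2+2n/q$ the number of lines containing at least $\nu$ of the points is
\begin{equation}\label{st}
\ll n^2\nu^{-3}+n\nu^{-1}.
\end{equation}
Next let $\mathsf X_i$ be independent positive semidefinite random matrices of size $d$, with $\|\mathsf X_i\|\le\mu$ and $\|\sum\E\mathsf X_i\|\le\mu$. The matrix Chernoff inequality \cite[Theorem 1.1]{T} gives
\begin{equation}\label{chernoff}
\operatorname{Prob}\Big(\big\|\textstyle\sum\mathsf X_i\big\|\ge t\mu\Big)\le d\,2^{-t}\qquad(t\ge6).
\end{equation}

\section{Applying the circle method}\label{circle}

\subsection{Lifting the sum to a torus}
Let $u_0=(1,0)$, and fix a smooth $\psi_0$ supported in $|u-u_0|\le1/2$ with $\psi_0(u_0)=1$. Write
$$
W_v(\diag(t,1)k_u)=|t|^{3/2}\omega_1(t,u),\qquad W_f(\diag(t,1)k_u)=|t|^{1/2}\omega_2(t,u).
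$$
Choose $f$ so that $\omega_2(t,u_0)$ is a nonzero constant for $\frac14\le t\le4$. Choose $v$ so that
$$
\omega_1(t,u)=V(t)\psi_0(u)e(X^{\varepsilon}u_2).
$$
The oscillating factor plays no role until Section~\ref{dual}. Put $\Lambda=(X/p^3)^{1/2}$, so that $\Lambda^2\asymp R^3P^{1/2}$, and $t_0=\diag(\Lambda^{-1},\Lambda^{-1},1,p^{-1})$. For $g\in G$ and a column $x\in\R^2$ define
\begin{multline}\label{Fdef}
\bF(g,x)=\frac{X^{1/2}}{c_p\,p^{9/2}}\int_{(\R/p\Z)^3}e\left(-\frac{z_3}p\right)\\
\times\bphi\big(u_{14}(z_1)u_{24}(z_2)u_{34}(z_3)u_{13}(x_1)u_{23}(x_2)gt_0\big)\,dz,
\end{multline}
and
$$
\cK(g,x)=\sum_{\substack{m\bmod p\\ m\not\equiv0,-h}}\langle\bF(g,x),\mathbf e_{m,1}\rangle\,\overline{\langle\bff(g),\mathbf e'_{m+h}\rangle}.
$$
The absolute value of $\cK$ is invariant under $\Gamma_1(p)\ltimes\Z^2$. We have
$$
\cK(g,x)=\sum_{\lambda\equiv(0,1)\,(p)}\hat\cK(g,\lambda)\,e(\lambda x/p),
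$$
with $\lambda$ an integral row vector. Write $\lambda=(0,l)\gamma$, where $l\ge1$ and $\gamma\in\Gamma$ is congruent to $\diag(l,\bar l)$ modulo $p$. Then $\rho(\gamma)\mathbf e_{m,1}=\mathbf e_{m\bar l^2,l}$ and $\rho(\gamma)\mathbf e'_n=\mathbf e'_{n\bar l^2}$. So Lemma~\ref{whittaker} and \eqref{fexp}, applied at $\gamma g$, give
\begin{equation}\label{khat}
\hat\cK(g,\lambda)=\frac1{p\Lambda}\sum_{h'l^2\equiv h\,(p)}\Delta^{(p)}_{l,h'}\left(\frac{\lambda g}{p\Lambda}\right)e\left(-\frac{h'\alpha(\gamma g)}p\right).
\end{equation}
Here
$$
\Delta_{l,h'}(u)=\frac{l^2}X\sum_{\substack{n-m=h'\\ n\neq0}}A(m,l)\lambda_2(|n|)\,\omega_1\left(\frac{ml^2}X,u\right)\overline{\omega_2\left(\frac{nl^2}X,u\right)},
$$
and $\Delta^{(p)}$ is the same sum restricted by $p\nmid m(ml^2+h)$. Since $f$ is bounded, every additive twist of the $n$-sum is $O(X^{1/2}/l)$. Parseval's identity then gives
\begin{equation}\label{parseval}
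\sum_{h'}|\Delta_{l,h'}(u)|^2\ll\frac{l^2}X\sum_{X\le ml^2\le2X}|A(m,l)|^2,
\end{equation}
and this remains true if $m$ is restricted to any set on both sides. In particular $\Delta_{l,h'}\ll l$.

Let $\cK_0$ be obtained from \eqref{khat} by keeping only the terms with $h'l^2=h$ and replacing $\Delta^{(p)}$ by $\Delta$. Put $\cK_1=\cK-\cK_0$. By unfolding, a function of the shape \eqref{khat} has square integral $\sum_{l,h'}l^{-2}\|\Delta^{(p)}_{l,h'}\|_2^2$ over $g\in\Gamma_1(p)\backslash G$ and $x\in(\R/\Z)^2$. Thus
$$
\mathfrak D:=\|\cK_0\|^2=\sum_{l^2|h}l^{-2}\|\Delta_{l,h/l^2}\|_2^2\ll1
$$
does not depend on $p$. The function $|\Delta_{1,h}|$ is $O(1)$-Lipschitz, and at $u_0$ it is a constant multiple of $|D_h(X)|/X$. Also a nonzero integer $h'l^2-h$ or $ml^2+h$ of polynomial size is divisible by $O(1)$ primes $p$, and larger $h'$ are negligible. From \eqref{parseval} and \eqref{rs} we conclude the following.

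\begin{lemma}\label{split}
We have $|D_h(X)/X|^4\ll\mathfrak D$ and $\E_p\|\cK_1\|^2\ll X^\varepsilon P^{-1}$.
\end{lemma}

\subsection{An estimate for the main term}
To evaluate $\cK_0$ at rational points we need to control its off-diagonal correlations.

\begin{lemma}\label{weil}
For an integer $\nu\ge1$ and $0<\varrho\le\infty$ we have
\begin{multline*}
\int_{\Gamma_1(p)\backslash G}\sum_\lambda\sum_{\substack{w\in\Z^2,\ |wg|\le\varrho\\ \det(\lambda,w)\ne0}}\hat\cK_0(g,\lambda)\overline{\hat\cK_0(g,\lambda+p\nu w)}\,dg\\
\ll X^\varepsilon(h,\nu)(p\Lambda)^{-1/2}\min(\varrho,\Lambda/\nu)^{3/2}.
\end{multline*}
\end{lemma}

Unfold, taking $\lambda=(0,l)\gamma$ and $w=(c,d)\gamma$ with $d$ modulo $c$. Let $l'$ be the greatest common divisor of $p\nu c$ and $l+p\nu d$, and let $c',d'$ be the quotients. Both $l^2$ and $l'^2$ divide $h$. After translating $\gamma g$ on the left by $n(d'/c')$, the integral depends on $d$ only through $l'$ and the factor
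$$
e\left(\frac{(h/l^2)d'+(h/l'^2)\overline{d'}}{pc'}\right).
$$
Write $|c|=c_0c_1$, where $c_0$ is the product of the primes which divide $c$ exactly once and do not divide $hp\nu$. We use Weil's bound modulo $c_0$ and count solutions of $l'\mid l+p\nu d$ modulo $c_1$. This bounds the sum over $d$ by $X^\varepsilon c_0^{1/2}c_1(l',\nu)/l'$.

Put $\varrho'=\min(\varrho,\Lambda/\nu)$. On the support we have $|\lambda g|\asymp p\Lambda$ and $|wg|\ll\varrho'$. This forces $c\ll p\Lambda\varrho'$ and confines $g$ to a set of measure $\ll p\Lambda\varrho'/(l|c|)$. The integrand is $\ll ll'(p\Lambda)^{-2}$. Since $\sum c_1^{-1/2}\ll X^\varepsilon$, summation over $c$ proves the lemma.

The omitted terms with $w\ne0$ parallel to $\lambda$ require $p\nu$ to divide a nonzero number $l\pm l'$. They occur for $O(X^\varepsilon)$ values of $\nu$, and contribute $O(X^\varepsilon)$ in total.

\subsection{Choosing the moduli}
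Divide the primes in $[Q,2Q]$ not dividing $h$ into $n_0$ sets $\mathcal Q_i$ of nearly equal size. Our moduli are
$$
r=q_1\cdots q_{n_0}s,\qquad q_i\in\mathcal Q_i,\qquad s\in[S,2S]\text{ prime},\quad s\nmid h.
$$
Thus $r\asymp R$, and there are $\gg RX^{-\varepsilon}$ of them. We evaluate $\cK$ at $x=b/r$ with $b\in(\Z/r\Z)^2$, using the measure
$$
\mathfrak I(\varphi)=\E_r\int_{\Gamma_1(p)\backslash G}\frac1{r^2}\sum_{b\bmod r}\varphi(g,b/r)\,dg.
$$
Lemma~\ref{weil} with $\nu=r$ gives $\mathfrak I(|\cK_0|^2)=\mathfrak D+O(X^\varepsilon P^{-1/4})$. With $\nu=r/q$, for a prime $q\mid r$, it shows that the $b$ which are not primitive modulo $r$ contribute $O(X^\varepsilon Q^{-1/2})$.

Put $\varrho^2=RP^{-1/4}$. Call $(g,b/r)$ \emph{good} if $b$ is primitive and the lattice $\{w\in\Z^2:wb\equiv0\bmod r\}$ has no nonzero vector with $|wg|\le\varrho$. We claim that the other primitive points contribute $O(X^\varepsilon P^{-1/8})$.

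Fix $g$ and $w=mw_0$ with $w_0$ primitive, and consider the points whose lattice has $w$ as a shortest vector. They lie on the $m$ circles which make up the group $\T_w=\{x:wx\in\Z\}$. Their denominators are divisible by $m$, so on each circle they are $\gg m/R^2$ apart. The frequencies of $\cK_0$ along a circle lie in an interval of length $O(\Lambda|w_0g|)$. By the large sieve the sum of $|\cK_0|^2$ over these points is
$$
\ll(R^2+\Lambda\varrho)\int_{\T_w}|\cK_0|^2\ll R^2P^{1/8}\sum_{\nu\in\Z}\sum_\lambda\hat\cK_0(g,\lambda)\overline{\hat\cK_0(g,\lambda+p\nu w)}.
$$
Now sum over $w$ and integrate over $g$. There are $O(\varrho^2+\varrho\,\mathrm{ht}(g)^{1/2})$ vectors $w$, where $\mathrm{ht}$ is the height in the cusp, and $\sum_\lambda|\hat\cK_0|^2\ll pX^\varepsilon$ pointwise. So the terms $\nu=0$ of the double sum give $O(\varrho^2)$. By Lemma~\ref{weil} the others give $O(X^\varepsilon(\Lambda\varrho/p)^{1/2})$, which is smaller. Multiplying by $X^\varepsilon R^{-3}\cdot R^2P^{1/8}$ proves the claim.

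The good points are well spaced. Indeed the lattice attached to a good $x=b/r$ has a basis with $|w_ig|\ll R^{1/2}P^{1/8}$. For any other point $x'=b'/r'\in\R^2$ we have $|w_i(x-x')|\ge1/r'$ for some $i$. Hence $|g^{-1}(x-x')|\gg R^{-3/2}P^{-1/8}\ge\Lambda^{-1}$. The large sieve in two dimensions now gives
$$
\mathfrak I(1_{\rm good}|\cK_1|^2)\ll X^\varepsilon R^{-3}\Lambda^2\|\cK_1\|^2\ll X^\varepsilon P^{1/2}\|\cK_1\|^2.
$$
Together with Lemma~\ref{split} this yields
\begin{equation}\label{sample}
\mathfrak D\ll\E_p\,\mathfrak I(1_{\rm good}|\cK|^2)+X^\varepsilon P^{-1/8}.
\end{equation}

\begin{remark}
The function $\cK$ has about $\Lambda^2$ frequencies, and we have used only about $\Lambda^2P^{-1/2}$ points. The average over $p$ in Lemma~\ref{split} pays for this. With a full set of points the parameter $\kappa$ below would exceed $p$, and Section~\ref{final} would give nothing.
\end{remark}

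\subsection{Passing to a horocycle}
The vectors $\rho(\gamma)^{-1}\mathbf e_{m,1}$, for $\gamma\in\Gamma_1(p)\backslash\Gamma$ and $m\not\equiv0\bmod p$, are orthonormal. Indeed they are distinguished by their characters under $u_{13},u_{23}$ and $\gamma^{-1}n(1)\gamma$. Hence there is a contraction $\mathsf C:\cV_1\to\cV_2\otimes\ell^2(\Gamma_1(p)\backslash\Gamma)$ with
$$
\sum_{\gamma\in\Gamma_1(p)\backslash\Gamma}|\cK(\gamma g,\gamma x)|^2=\|\langle\mathsf C\bF(g,x),\bff(g)\rangle\|^2,
$$
the inner product being taken in the factor $\cV_2$.

Let $Y$ be a large constant times $RP^{1/4}$, and let $\mathcal U$ be the disc of radius $1/2$ about $(0,1)$. By M\"obius inversion, the lattice of a good point has $\gg Y/r$ primitive vectors $w$ with $wg\in Y^{1/2}\mathcal U$. All but $O(1)$ of them are primitive in $\Z^2$, because any two which are divisible by the same prime $q\mid r$ must be parallel. We insert this count in \eqref{sample} and unfold $w$ to $(0,1)$. Then $x=(t/r,0)$ and $g=n(y)a(1/Y)k_u$ with $u\in\mathcal U$. We absorb $k_u$ into $v$ and $f$, and abbreviate $\bff(y)=\bff(n(py)a(1/Y))$.

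\begin{lemma}\label{reduce}
We have $\mathfrak D\ll X^\varepsilon P^{-1/8}+\sup_{p,u}\mathfrak M$, where
$$
\mathfrak M=\E_r\frac1r\sumstar_{t\bmod r}\int_0^1\big\|\big\langle\mathsf C\bF\big(n(py)a(1/Y),(t/r,0)\big),\bff(y)\big\rangle\big\|^2dy.
$$
\end{lemma}

\section{Estimation of $\mathfrak M$: the dual sum}\label{dual}

\subsection{Exchanging roots}
Put $J=pY$ and $H=\Lambda Y^{1/2}$. Then
\begin{equation}\label{sizes}
H/r^2\asymp P^{3/8},\qquad Jr/H\asymp P^{7/8}.
\end{equation}
The function $\bF$ depends only on the restriction of $W_v$ to $GL(2)$. The oscillating factor in $\omega_1$ has derivative $\gg X^\varepsilon$ along $E_{12}$, also after translation by $k_u$. By repeated integration by parts we may therefore replace $v$ by $E_{12}v'$, with $\cS(v')\ll X^{O(\varepsilon)}$ and a negligible error. The operator $E_{12}$ multiplies the coefficient of $e(jy)$ in $\bF$ by $2\pi ij/J$.

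Let $N$ be the abelian unipotent group with coordinates
$z=\left(\begin{smallmatrix}z_{12}&z_{14}\\z_{32}&z_{34}\end{smallmatrix}\right)$.
Let $\mathbf m(g_1,g_2)$ act by $g_1$ on the coordinates $1,3$ and by $g_2$ on the coordinates $2,4$. For an integral $2\times2$ matrix $\xi$ put
$$
\bphi_\xi(g)=\int_{N(p\Z)\backslash N(\R)}\bphi(zg)\,e(-\operatorname{tr}(\xi z)/p)\,dz.
$$
For $\gamma_1,\gamma_2\in\Gamma$ we have
\begin{equation}\label{equivar}
\bphi_\xi(\mathbf m(\gamma_1,\gamma_2)g)=\rho(\mathbf m(\gamma_1,\gamma_2))\,\bphi_{\gamma_2^{-1}\xi\gamma_1}(g).
\end{equation}
For $j\ne0$ let $\xi_j=\diag(j,1)$ and $\iota_j(g)=\mathbf m(g,\xi_jg\xi_j^{-1})$, and define on $G$
$$
\Psi_j(g)=\Psi_j^v(g)=jJ^{-1/2}p^{-3}\,\bphi_{\xi_j}\big(\iota_j(g)\,\mathbf m(p,\diag(J,1))\big).
$$
By \eqref{equivar}, $\Psi_j(\gamma g)=\rho(\iota_j(\gamma))\Psi_j(g)$ for $\gamma\in\Gamma_0(j)$. The values lie in the subspace $\cV\subset\cV_1$ on which $u_{14}(1)$ and $u_{32}(1)$ act trivially and $u_{34}(1)$ acts by $e(1/p)$.

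Consider the coefficient of $\bphi$ along $E_{12},E_{14},E_{34}$ with character $e((jz_{12}+z_{34})/p)$. Expanding it in $z_{32}$ and using \eqref{equivar}, we find that it equals
$$
\sum_{m\in\Z}\rho(u_{24}(-m))\,\bphi_{\xi_j}(u_{24}(m)g).
$$
Its average over $z_{24}\in\R/p\Z$ is therefore $\Pi\int_\R\bphi_{\xi_j}(u_{24}(b)g)\,db$, where $\Pi=\E_{m\bmod p}\,\rho(u_{24}(m))$. The spaces $\rho(u_{24}(m))\cV$ are mutually orthogonal, so $\sqrt p\,\Pi$ is an isometry on $\cV$. The substitution $b=jx+\beta J/H$ gives
$$
\bF\big(n(py)a(1/Y),(x,0)\big)=\frac{2\pi i}{c_p}\sqrt p\,\Pi\int_\R\sum_{j\ne0}e(jy)\,\Psi_j^{u_{24}(\beta)v'}\big(n(x)a(1/H)\big)\,d\beta.
$$
Replacing $v'$ by $E_{32}v'$ multiplies the integrand by $-2\pi i\beta$. This supplies any power of decay in $\beta$, while a given Sobolev norm of $u_{24}(\beta)v'$ grows polynomially. So it is enough to bound $\mathfrak M$ by $X^{-\delta}\cS(v)^2$, for an arbitrary smooth $v$, when $\bF$ is replaced by
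\begin{equation}\label{psisum}
\sqrt p\,\Pi\sum_{j\ne0}e(jy)\Psi_j\big(n(t/r)a(1/H)\big).
\end{equation}
For the rest of this section we suppress the factors $\cS(v)$.

\subsection{The mean square of the $\Psi_j$}

\begin{lemma}\label{meansq}
Let $\Omega\subset G$ be compact, and let $\|g_0\|\le P$. Then
$$
\sum_{j\ne0}\frac1{|j|}\left(1+\frac{|j|}J\right)\sum_{\gamma\in\Gamma_0(j)\backslash\Gamma}\ \sup_{g\in g_0\Omega}\|\Psi_j(\gamma g)\|^2\ll1.
$$
For a prime $Q\le q\le2S$, the terms in which $q$ divides both $j$ and the lower left entry of $\gamma$ contribute $O(q^{-2})$.
\end{lemma}

The operator $E_{12}E_{34}-E_{14}E_{32}$ acts on $\Psi_j$ by $-4\pi^2j/J$, so powers of $1+|j|/J$ are absorbed in the Sobolev norm. The matrices $\xi_j\gamma$ are inequivalent under left multiplication by $\Gamma$, and have trivial stabilizers. We apply \eqref{equivar}, Sobolev's inequality in both $GL(2)$ variables, unfolding in the second variable, and Parseval's identity on $N$. This bounds the sum by finitely many expressions
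$$
p^{-6}\sup_{\|g_1\|\ll P}\int_{\Gamma\backslash G}\int_{N(p\Z)\backslash N(\R)}\big\|\bphi\big(z\,\mathbf m(pg_1,J^{1/2}g_2)\big)\big\|^2dz\,dg_2,
$$
with $v$ replaced by its derivatives. The $g_2$ of height above $S^3$ contribute $O(p^{O(1)}S^{-3})$. For the others the inner integral is $O(p^6)$ by \eqref{equi} and \eqref{norms}, since $n_0$ is large.

In the second assertion the first column of $\xi_j\gamma$ is divisible by $q$. So we may average $\bphi$ on the left over the $q^2$ elements $u_{12}(pb/q)u_{14}(pb'/q)$. Each nontrivial one lies in the double coset of $\diag(q,1,1,q^{-1})$ at $q$. There the spherical function is $\ll q^{-3}(1+|\lambda_1(q)|^2)\ll q^{-2}$. Thus the averaged form has mean square $O(p^6q^{-2})$, and the same argument applies.

The lemma disposes of the terms of \eqref{psisum} with $(j,r)>1$. Write $n(t/r)a(1/H)=\gamma g$, where $\gamma\in\Gamma$ has first column $(t,r)$ and bottom row $(r,d)$ with $0<d\le r$. By \eqref{sizes}, $g$ lies in a fixed set $g_0\Omega$. Each class in $\Gamma_0(j)\backslash\Gamma$ arises from $O(1+R^2/|j|)$ pairs $(r,d)$. So these terms contribute $\ll X^\varepsilon\sum_{q\ge Q}q^{-2}\ll X^\varepsilon Q^{-1}$ to $\mathfrak M$.

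Now let $(j,r)=1$. We may take $p\mid t$, and choose $k\equiv0\bmod p$ with $jkt\equiv-1\bmod r$. Then $\gamma=\left(\begin{smallmatrix}*&t\\jk&r\end{smallmatrix}\right)\in\Gamma_0(j)$ satisfies
$$
n(t/r)=\gamma\,\bar n(-jk/r)\,a(r^2),\qquad\iota_j(\gamma)\equiv\diag(\bar r,\bar r,r,r)\bmod p.
$$
Define $\bG(c,j)$ by the Fourier expansion
\begin{equation}\label{Gdef}
\Psi_j\big(\bar n(pjx)a(r^2/H)\big)=\sum_{c\in\Z}\bG(c,j)e(cx).
\end{equation}
After renaming $\overline{pt}$ as $t$, we are left with
\begin{equation}\label{MG}
\mathfrak M(\bG)=\E_r\frac1r\sumstar_{t\bmod r}\int_0^1\Big\|\Big\langle\mathsf C_r\sum_{(j,r)=1}\sum_c\bG(c,j)\,e\Big(\frac{ct\bar j}r+jy\Big),\bff(y)\Big\rangle\Big\|^2dy,
\end{equation}
where the $\mathsf C_r$ are contractions on $\cV$. The array $\bG$ depends smoothly on the real parameter $r$ in \eqref{Gdef}, and $r\,\partial\bG/\partial r$ is an array of the same kind. By the fundamental theorem of calculus and Minkowski's inequality we may fix this parameter. From now on $\bG$ does not depend on the modulus.

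\subsection{Properties of the dual coefficients}
Put $\kappa=P^{9/10}$. Integration by parts and \eqref{sizes} show that $\bG$ is negligible outside
\begin{equation}\label{box}
|c|\le p\kappa R,\qquad|j|\le P^2R.
\end{equation}
On the subspace of $\cV$ where $u_{12}(1)$ acts by $e(j/p)$, consider the operator $\rho(u_{31}(j)u_{42}(1))$. Taken together these form a unitary operator on $\cV$ of order $p$. Let $\cV^{(c)}$ be its eigenspace for $e(c/p)$. The shift $x\mapsto x+1/p$ in \eqref{Gdef} shows that
\begin{equation}\label{class}
\bG(c,j)\in\cV^{(c)}.
\end{equation}
Call an array \emph{admissible} if it is supported in \eqref{box}, satisfies \eqref{class}, and has the following three properties.
\begin{enumerate}
\item[(i)] $\|\bG\|_2\le1$.
\item[(ii)] $\|\sum\bG(c,j)e(cx+jy)\|\le QR^{1/2}$ for all $x,y$.
\item[(iii)] $\bG=\bG_1+\bG_2$, where $\|\bG_2\|_2\le P^{-1}$, the array $\bG_1$ is supported on the points of \eqref{box} with $1\le\gcd(c,j)\le Q/2$, and $\|\bG_1(c,j)\|^2\le Q^{1/2}/R$.
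\end{enumerate}

\begin{lemma}\label{admissible}
If $a_0$ is large enough, the restriction of $\bG$ to \eqref{box} is a bounded multiple of an admissible array.
\end{lemma}

Property (i) follows from Lemma~\ref{meansq}, since the $\bar n(b)$ with $b\bmod j$ are inequivalent under $\Gamma_0(j)$. For (ii) and (iii) we can afford to lose $p^{O(1)}$.

Repeat the exchange of roots with $(E_{31},E_{14})$ in place of $(E_{32},E_{24})$. It expresses $\bphi_{\xi_j}$ through the coefficient along $E_{12},E_{31},E_{32},E_{34}$. Now apply the inverse transpose followed by the permutation $(12)(34)$. Up to sign, this carries those four directions and $E_{42}$ to $E_{12},E_{24},E_{14},E_{34}$ and $E_{13}$. It replaces $\pi_1$ by its contragredient. The integral over $\beta$ is handled as before. So we may assume that the Fourier series in (ii) is
$$
R^{1/2}\,\Phi\big(u_{13}(px)\,n(py)\diag(R^{-1},1)\big).
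$$
Here $\Phi$ is a coefficient along the fourth column, as in \eqref{Fdef} but without the normalizing factor, translated on the right by a diagonal matrix with entries $p^{\pm O(1)}$. Then (ii) follows from \eqref{norms}.

Let $g\in R^{-1/2}G$, $\lambda=(0,l)\gamma$ and $u=\lambda g$. The coefficient of $e(\lambda x/p)$ in $\Phi(u_{13}(x_1)u_{23}(x_2)g)$ is
$$
\Phi_\lambda(g)=\rho(\gamma)^{-1}\sum_{n\ne0}\mathbf a_{n,l}(u)\,e\big(n\alpha(R^{1/2}\gamma g)/p\big).
$$
By Lemma~\ref{whittaker} and \eqref{gauge} there are numbers $b_{n,l}\ge0$ with
\begin{equation}\label{abound}
\begin{gathered}
(1+|n|/R)^2\|\mathbf a_{n,l}(u)\|^2\ll p^{O(1)}R^{-2}\,b_{n,l}\,|u|^{2\sigma-2}(1+|u|)^{-6},\\
\sum_{n,l}\tau(|n|)\,b_{n,l}\,l^{\sigma-2}\ll1.
\end{gathered}
\end{equation}
At $g=n(y)\diag(R^{-1},1)$ and $\lambda=(c,d)$ we have $u=(c/R,cy+d)$. Let $K$ be a large fixed power of $P$. We first remove the terms which violate one of
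\begin{equation}\label{bulk}
l\le K,\qquad K^{-1}\le|u|\le K,\qquad|c|\ge RK^{-3}.
\end{equation}
By Cauchy's inequality in $d$, their mean square is $\ll R\int_0^1\sum(1+|u|)^2\|\Phi_\lambda\|^2dy$. Thicken the horocycle by Sobolev's inequality, fold it to $\Gamma\backslash G$, and unfold with respect to $\lambda$. This gives the bound
$$
p^{O(1)}\sum_{n,l}\frac{b_{n,l}}{l^2}\int|u|^{2\sigma-2}(1+|u|)^{-4}\,\frac{\mathcal N}R\,du.
$$
Here $\mathcal N$ bounds the number of primitive $w\in\Z^2$ such that $|wg|\asymp1$ and \eqref{bulk} fails, up to constants, with $u=(0,l)g$ and $|c|=l|w_1|$. We always have $\mathcal N\ll R$. If only the third condition fails, then each $w_1$ allows $O(1+l/|u|)$ values of $w_2$, and $\mathcal N\ll R/K$. So the removed terms have mean square $O(p^{O(1)}K^{-\sigma})$. We fix $K$ so large that they can be put in $\bG_2$.

Let $\bG^{(l)}$ be the contribution of the terms \eqref{bulk} with a given $l$, and put $c_0=c/l$. The substitution $u_2=cy+d$ shows that $\bG^{(l)}(c,j)$ is $R^{1/2}/(p|c|)$ times an integral over $|u_2|\le K$ of unimodular multiples of
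$$
\sum_{\substack{d\bmod pc_0\\(d,c_0)=1}}\rho(\gamma)^{-1}\sum_n\mathbf a'_{n,l}(u)\,e\left(\frac{na+jd}{pc_0}\right),\qquad\gamma=\begin{pmatrix}a&*\\c_0&d\end{pmatrix}.
$$
The vectors $\mathbf a'_{n,l}$ differ from $\mathbf a_{n,l}$ by phases independent of $d$ and $j$. At the cost of $p^{O(1)}$ we fix $\gamma$ modulo $p$. Let $m\mid c_0$ with $p\nmid m$, and put $c_1=p|c_0|/m$. We sum the square of the last expression over $j\equiv0\bmod m$ by Parseval's identity. This groups the $d$, and hence the $a$, into classes modulo $c_1$. By M\"obius inversion the sum of $e(na'/pc_0)$ over the $a'\equiv a\bmod c_1$ prime to $c_0$ is
$$
\sum_{\substack{kk'=m,\ k\mid n\\(k',c_1)=1}}\mu(k')\,k\,e\left(\pm\frac{(n/k)\,a\,\overline{k'}}{c_1}\right).
$$
A second application of Parseval's identity, over $a\bmod c_1$, and \eqref{abound} give
$$
\sum_{\substack{|j|\le P^2R\\ m\mid j}}\|\bG^{(l)}(c,j)\|^2\ll\frac{(pK)^{O(1)}}R\sum_{k\mid m}\frac km\sum_{k\mid n}b_{n,l}.
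$$
The case $m=1$ gives the pointwise bound in (iii). It also shows that the $c$ divisible by a power of $p$ exceeding $Q^{1/4}$ have total square $O((pK)^{O(1)}Q^{-1/4})$. For any other pair with $\gcd(c,j)>Q/2$ we can take some $m\ge Q^{1/2}$. Summing over these $m$ and over the $O(KR/m)$ multiples $c$ of $m$, we get $O((pK)^{O(1)}Q^{-1/2})$. This proves the lemma for large $a_0$.

It remains to show that $\mathfrak M(\bG)\ll X^{-\delta}$ for every admissible $\bG$. The form $\pi_1$ will not appear again.

\section{Spreading out the dual sum}\label{spread}

\subsection{Dense lines}
In this section $\T$ is a quotient of $(\R/\Z)^2$ by a finite subgroup, so its characters form a sublattice of $\Z^2$. A \emph{polynomial} is a trigonometric polynomial on $\T$ with frequencies of size $Q^{O(1)}$. The exponents of $Q$ and $K$ may now depend on $n_0$. The prime $q$ runs over one of the sets $\mathcal Q_i$.

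A \emph{plane} is a coset of the $q$-torsion subgroup $\T[q]$. A \emph{line} is a coset of one of its $q+1$ subgroups $\theta$ of order $q$. We write $A_\theta$, $A_{[q]}$ and $A_\mu$ for the averages over $\theta$, over $\T[q]$, and over the kernel of a character $\mu$. The operators $A^0_\theta=A_\theta-A_{[q]}$ are mutually orthogonal projections. A nonzero frequency is divisible by $O(1)$ primes $q$, so for a polynomial $\varphi$
\begin{equation}\label{planes}
\E_q\|A_{[q]}\varphi-\E\varphi\|^2\ll Q^{-1}(\log Q)\|\varphi\|^2.
\end{equation}
Similarly the average of $\|A_{[qq']}\varphi-\E\varphi\|^2$ over $q\ne q'$ is $\ll Q^{-2}(\log Q)^2\|\varphi\|^2$. For a measurable family $\cL$ of lines let $|\cL|=\E_q\sum_\theta\operatorname{meas}(\cL_\theta)$, where $\cL_\theta$ is the union of its members parallel to $\theta$.

\begin{lemma}\label{lines}
Let $K$ be a sufficiently small fixed power of $Q$. Let $0\le w\le1$ be a polynomial with $\E w\le\beta$, where $0<\beta\le Q^{-3}$. Suppose that $\cL$ has at most one line in each plane, that $w$ has mean at least $1/K$ on each line of $\cL$, and that $|\cL|\ge\beta/K$. Then some line of $\cL$ lies in a coset of $\ker\mu$, with $\mu\ne0$, on which $w$ has mean at least $K^{-O(1)}$.
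\end{lemma}

If all frequencies of $w$ are multiples of one primitive $\mu$, the mean of $w$ on a line is its mean on a coset of $\ker\mu$ or of $\ker q\mu$, and we are done. In general we shall find $\theta$ such that the hypotheses hold on $\T/\theta$ for $w'=(A_\theta w)^2$ and $\beta'=\E w'$, with $K^{O(1)}$ in place of $K$, and for a family of images of lines of $\cL$. The conclusion on $\T/\theta$ implies the conclusion on $\T$. Each step doubles the size of the frequencies and multiplies the index of the character lattice by at least $Q$. So after $O(1)$ steps all frequencies are parallel.

Let $E=\{w\ge1/(2K)\}$, a set of measure at most $2K\beta$. Each line of $\cL$ has at least $Q/(2K)$ points in $E$. Let $E_q$ be the part of $E$ covered by the lines of order $q$. Cauchy's inequality gives
$\E_{q\ne q'}\operatorname{meas}(E_q\cap E_{q'})\gg\beta K^{-5}$.
Discard the cosets of $\T[qq']$ which have more than $K^{10}Q^2$ points of $E$. Discard also those in which $E_q\cap E_{q'}$ makes up less than $K^{-7}$ of $E$. By the two-prime form of \eqref{planes} this loses $O(\beta K^{-6})$.

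Consider a remaining coset, with $n$ points of $E$. It contains at most $2Kn/Q$ lines of $\cL$ of each order, and at least $nK^{-7}$ pairs of these lines cross. Hence $n\gg Q^2K^{-9}$. The bipartite graph of crossings has at most $K^{O(1)}Q$ vertices and at least $K^{-O(1)}Q^2$ edges. So some edge lies in at least $K^{-O(1)}Q^2$ four-cycles.

Identify the coset with $\T[q]\times\T[q']$. The lines are $\ell\times\{b'\}$ and $\{b\}\times\ell'$, and they are determined by $b'$ and by $b$ respectively. Since two points determine a line, the two lines of order $q$ in a four-cycle have the same $\ell$, and the other two have the same $\ell'$. Thus a single grid $\ell\times\ell'$ contains $K^{-O(1)}Q^2$ points of $E$. Let $\theta$ be the direction of $\ell$. In $\T/\theta$ the grid is the image of a line of $\cL$, and $w'$ has mean at least $K^{-O(1)}$ on it.

Choose one grid from each remaining coset. This gives families $\cL^\theta$ on the tori $\T/\theta$, with at most one line in each plane, and $\E_q\sum_\theta|\cL^\theta|\ge K^{-O(1)}\beta$. On the other hand $\E_q\sum_\theta\|A_\theta w\|^2\ll K\beta$ by \eqref{planes}. So a suitable $\theta$ exists, and the lemma is proved.

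\subsection{The effect of one prime}
For a function $F$ on $\T$ with values in $\cV$, let $\mathfrak t(F,M)$ be the square of its $L^2$ distance from the functions bounded by $M$.

\begin{lemma}\label{step}
Let $F$ be a polynomial with $\|F\|_2\le Q$, none of whose frequencies is divisible by an integer exceeding $Q/2$. Let $Q^4\le M\le X$. For every small $\varepsilon_0>0$ there is $\delta_0>0$ such that
$$
\E_q\sum_\theta\mathfrak t\big(A_\theta F,MQ^{2\varepsilon_0-1}\big)\ll(\log Q)\,\mathfrak t(F,M)+Q^{-\delta_0}(1+\|F\|_2^2).
$$
\end{lemma}

Put $Z=1+\|F\|_2^2$. Using a de la Vall\'ee Poussin kernel, write $F=F'+F''$, where $F'$ is a polynomial bounded by $O(M)$ and $\|F''\|_2^2\le\mathfrak t(F,M)$. We have $A_\theta F=A^0_\theta F$, and the contribution of $F''$ is acceptable. So is the part of $F'$ where $\|F'\|\le MQ^{\varepsilon_0-1}$.

Split the rest of $F'$ into $O(\log Q)$ pieces $F'1_E$, where $\|F'\|\asymp M'$ on $E$ and $MQ^{\varepsilon_0-1}\ll M'\ll M$. A Fej\'er mean of a Lipschitz majorant of $1_E$ gives a polynomial $0\le w\le1$ with $w\ge1/2$ on $E$ and
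$$
\E w\le\beta,\qquad\beta\asymp Z/M'^2\ll Q^{-4}.
$$
Let $K$ be a very small power of $Q$. By \eqref{planes}, the part of $E$ in planes with more than $Kq$ points of $E$ has average measure $O(\beta K^{-1}\log Q)$. We discard it. On the other planes $A_{[q]}(F'1_E)\ll KM/Q$, and we sort the lines by their number $\nu$ of points of $E$.

If $\nu\le K^2$ then $A_\theta(F'1_E)\ll K^2M/Q$, which is acceptable. In a plane with $n\le Kq$ points of $E$, \eqref{st} gives $\sum\nu^2\ll nq/K$ for the lines with $K^2<\nu\le q/K$. So these lines contribute $O(Z/K)$ to the mean square.

There remain the lines with $\nu>q/K$, of which there are $O(K^2)$ in each plane. Let $K_1$ be a large fixed power of $K$. For primitive $\mu$, taken up to sign, put
$$
\psi_\mu=\min\Big(1,\ K_1^2\sum_{m\ge1}(A_{m\mu}w-\E w)^2\Big),\qquad\mathcal N=\sum_\mu\psi_\mu.
$$
Distinct $\mu$ are independent random variables on $\T$. So the divisor bound gives
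\begin{equation}\label{Nbound}
\E\mathcal N+\E\mathcal N^2\ll Q^\varepsilon K_1^2\beta.
\end{equation}
Call a line \emph{special} if it lies in a coset of $\ker\mu$ on which $\psi_\mu=1$. We claim that the remaining lines which are not special form a family $\cL$ with $|\cL|\le\beta/K$, so that they too contribute $O(Z/K)$. If not, first remove those which lie in a coset of some $\ker m\mu$, with $q\mid m$, where $w$ has mean at least $2/K_1$. These have measure $O(Q^{\varepsilon-1}K^2K_1^2\beta)$. Then keep one line in each plane. Lemma~\ref{lines}, with $K^4$ in place of $K$, produces a special line, which is a contradiction.

On the special lines of each piece we estimate the whole of $A^0_\theta F'$. For $\theta\subset\ker\mu$ we have, since $\E F=0$,
$$
A^0_\theta F'=(A_\theta-A_\mu)F'+A_\mu F-(A_\mu F''-\E F'')-(A_{[q]}F'-\E F').
$$
We integrate the square of each term over $\{\psi_\mu=1\}$, sum over $\mu$ and average over $q$.
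\begin{itemize}
\item For the first term we use the analogue of \eqref{planes} on each coset of $\ker\mu$. This gives $Q^{\varepsilon-1}\E(\|F'\|^2\mathcal N)\ll Q^{\varepsilon-1}MZ^{1/2}\|\mathcal N\|_2$.
\item The second term has at most $Q$ frequencies, so it gives $O(QZ\,\E\mathcal N)$.
\item The third gives at most $\|F''\|_2^2$.
\item In the fourth we may replace $\mathcal N$ by $A_{[q]}\mathcal N$. As $\mathcal N$ is $Q^{O(1)}$-Lipschitz, \eqref{planes} applies to it with a negligible error. We get $\ll Q^\varepsilon MZ^{1/2}(Q^{-1}\|\mathcal N\|_2+Q^{-1/2}\E\mathcal N)$.
\end{itemize}
By \eqref{Nbound} the total is $\ll\|F''\|_2^2+Q^{\varepsilon-\varepsilon_0}K_1^2Z$. Taking $K$ small enough in terms of $\varepsilon_0$ completes the proof.

\subsection{Restricting to a sublattice}
Write $r=r_1s$. For $t_1\bmod r_1$ let $\bG_{r_1,t_1}$ be $r_1^{1/2}$ times the restriction of $\bG$ to the pairs with
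$$
c\equiv t_1j\bmod r_1,\qquad(j,r_1)=1.
$$
Its square norm has mean at most $1$ over $t_1$, and $\bG_2$ contributes at most $P^{-2}$ to this. For $\bG_1$ the coprimality condition follows from the congruence.

Impose the congruence on $\bG_1$ one prime at a time, and let $F_i$ be the Fourier series obtained after $i$ primes. Then $F_i=q_i^{1/2}A_\theta F_{i-1}$, where $\theta$ is uniform among $q_i$ of the directions. Two frequencies survive together only if $q_1\cdots q_i$ divides their determinant. So (iii) gives
$$
\E\|F_i\|_2^4\ll X^\varepsilon+R\cdot Q\cdot Q^{1/2}R^{-1}\ll Q^{3/2}.
$$
Hence the cases with $\|F_i\|_2>Q$ contribute $O(Q^{-1/2})$ to the mean square. Put $M_i=Q^{1+i/n_0}(R/Q^i)^{1/2}$. By (ii) and (iii) we have $\mathfrak t(F_0,M_0)\le P^{-2}$. We apply Lemma~\ref{step} $n_0$ times with $\varepsilon_0=1/(4n_0)$, and note that $M_{n_0}=Q^2S^{1/2}$. Finally we restore \eqref{class} and the support in $c$, by averaging over $x\mapsto x+1/p$ and by a de la Vall\'ee Poussin kernel. Both operations are bounded on $L^2$ and on $L^\infty$. We have proved the following.

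\begin{lemma}\label{flat}
There are $\delta_1>0$ and decompositions $\bG_{r_1,t_1}=\bG^\flat+\bG^\sharp$ with
$$
\Big\|\sum\bG^\flat(c,j)e(cx+jy)\Big\|\ll Q^2S^{1/2},\qquad\E_{r_1,t_1}\|\bG^\sharp\|_2^2\ll X^{-\delta_1}.
$$
Both parts satisfy \eqref{class}, and are supported on $c\equiv t_1j\bmod r_1$, $|c|\le2p\kappa R$.
\end{lemma}

\section{Estimation of $\mathfrak M$: final analysis}\label{final}

\subsection{Applying Cauchy and Poisson}
Represent $t_1$ by a multiple of $p$, and index the arrays of Lemma~\ref{flat} by $(n,j)\in\Z^2$, where $c=r_1n+t_1j$. For such an array $\mathbf B$ and $k\in(\Z/s\Z)^\times$ put
$$
(\mathsf R_s\mathbf B)(k,y)=s^{-1/2}\sum_{n,j}\mathbf B(n,j)\,e(kn/s+jy).
$$
Let $v(k,y)=\sum_j\hat v(k,j)e(jy)$ be a $\cV$-valued function, with counting measure in $k$. Put
$$
(\mathsf Tv)(t,y)=\sum_{s\nmid j}\hat v(t\bar j,j)e(jy),\qquad
\langle\mathsf P_sv,v\rangle=\sumstar_{t\bmod s}\int_0^1\|\langle\mathsf C_r\mathsf Tv(t,y),\bff(y)\rangle\|^2dy.
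$$
Then $\mathsf T$ is a contraction and $0\le\mathsf P_s\le1$. Both operators act separately on each coset $y+s^{-1}\Z$. In \eqref{MG} we drop the condition $(t,r_1)=1$ and use Parseval's identity modulo $r_1$. This gives
\begin{equation}\label{MP}
\mathfrak M(\bG)\le\E_{r_1,t_1}\E_s\langle\mathsf P_s\mathsf R_s\bG_{r_1,t_1},\mathsf R_s\bG_{r_1,t_1}\rangle.
\end{equation}

Let $v_s$ be arbitrary functions. We apply Cauchy's inequality to $\E_s\langle\mathsf R_s\mathbf B,v_s\rangle$ in the variables $n,j$, and keep the projection to $\cV^{(r_1n)}$ which is allowed by \eqref{class}. This projection is $\E_{l\bmod p}\,e(-nl/p)\mathsf Z^l$ for a unitary $\mathsf Z$. We majorize the range $|n+t_1j/r_1|\le2p\kappa S$ by a function with compactly supported Fourier transform, and apply Poisson summation in $n$. The surviving terms have
$$
\frac{k'}{s'}-\frac ks-\frac lp=\frac m{pss'},\qquad l\in\Z,\quad|m|\le\frac{2S}\kappa.
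$$
For $s=s'$ only $m=0$ occurs. The outcome is
\begin{equation}\label{poisson}
|\E_s\langle\mathsf R_s\mathbf B,v_s\rangle|^2\ll\kappa\|\mathbf B\|_2^2\left(\frac{\log S}S\,\E_s\|v_s\|^2+\E_{s\ne s'}|\mathcal B(v_s,v_{s'})|\right),
\end{equation}
where
$$
\mathcal B(v,v')=\sum_{\substack{|m|\le2S/\kappa\\(m,ss')=1}}\int_0^1\big\langle v(k_m,y),\mathsf Z_mv'(k'_m,y+m\omega)\big\rangle\,dy,\qquad\omega=\frac{t_1}{pr_1ss'}.
$$
Here $k_m\equiv-m\overline{ps'}\bmod s$ and $k'_m\equiv m\overline{ps}\bmod s'$, and the $\mathsf Z_m$ are contractions independent of $t_1$. Given $s,k,m$, there are $O(1)$ primes $s'$ with $k_m=k$. Hence
\begin{equation}\label{rows}
\E_{s'}\sum_m\|v_s(k_m,\cdot)\|^2\ll\kappa^{-1}(\log S)\|v_s\|^2.
\end{equation}
Taking $v_s=\mathsf R_s\mathbf B$ we deduce that $\E_s\|\mathsf R_s\mathbf B\|^2\ll(\log S)\|\mathbf B\|_2^2$. So $\bG^\sharp$ contributes $O(X^{\varepsilon-\delta_1})$ to \eqref{MP}. From now on $\mathbf B=\bG^\flat$, and then $\mathsf R_s\mathbf B\ll Q^2$ pointwise.

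We may let the representative $t_1$ run over any number of periods. Then Lemma~\ref{multi} applies to the points $n(p(y+m\omega))a(1/Y)$, with $M=p(ss')^2$ and $L=S^{O(1)}$.

\subsection{Removing the exceptional cosets}
Put $\mathsf F(y)=\bff(y)\bff(y)^*$. Fix a Lipschitz function $0\le\chi\le1$, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$, and let
$$
\chi_s(y)=\chi\big(p\,\|\E_{b\bmod s}\mathsf F(y+b/s)\|\big).
$$
By \eqref{schur} and \eqref{equi} we have $\|\int_0^1\mathsf F\|\le2/p$. The average over $b$ retains only the Fourier coefficients of $\mathsf F$ at multiples of $s$, and those beyond $X$ are negligible. Therefore
$$
\E_s\int_0^1(1-\chi_s)\ll P^2S^{-1}\log S.
$$
Apply \eqref{poisson} with $v_s=(1-\chi_s)\mathsf R_s\mathbf B$. The pointwise bound and Lemma~\ref{multi} with $k=2$ give
$$
\kappa\,\E_{t_1}\E_{s\ne s'}|\mathcal B(v_s,v_{s'})|\ll SQ^4(P^2S^{-1}\log S)^2\ll Q^{-4}.
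$$
Multiplication by $\chi_s$ commutes with $\mathsf P_s$. So we may replace $\mathsf P_s$ by $\chi_s\mathsf P_s$ in \eqref{MP}, with an error $O(Q^{-1})$.

The gain from this is the following. If $v$ is supported on a single value of $k$, then $\mathsf Tv(t,y+b/s)$ is a unimodular multiple of $\mathsf Tv(t,y)$. Averaging over $b$ we obtain
\begin{equation}\label{onerow}
\langle\chi_s\mathsf P_sv,v\rangle\le4p^{-1}\|v\|^2.
\end{equation}

\subsection{Comparison with independent subspaces}
We now apply \eqref{poisson} with $v_s=\chi_s\mathsf P_s\mathsf R_s\mathbf B$. Split $\mathcal B$ into $O(\log S)$ parts according to the power $2^a$ exactly dividing $m$, and fix one part. Let $\mathsf W$ and $\mathsf W'$ be the restrictions to the corresponding $k_m$ and $k'_m$. These residues are distinct, and we index them by $m$. Our part is $\langle\mathsf Wv_s,\mathsf L\mathsf W'v_{s'}\rangle$, where
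$(\mathsf L\varphi)(m,y)=\mathsf Z_m\varphi(m,y+m\omega)$.
Put
$$
\zeta=P^{-19/20},\qquad\mathsf B=\mathsf W\chi_s\mathsf P_s\mathsf W^*,\qquad\mathsf E=\mathsf B(\mathsf B+\zeta)^{-1},
$$
and define $\mathsf E'$ in the same way for $s'$. By the spectral theorem
$\|(1-\mathsf E)\mathsf Wv_s\|^2\le\zeta\|\mathsf R_s\mathbf B\|^2$.
In view of \eqref{rows}, inserting $\mathsf E$ and $\mathsf E'$ changes the mean of $\kappa|\mathcal B|$ by $O(X^\varepsilon(\kappa\zeta)^{1/2})=O(X^\varepsilon P^{-1/40})$. What remains is at most
$$
\|\mathsf Wv_s\|\,\langle\mathsf H\varphi,\varphi\rangle^{1/2},\qquad\varphi=\mathsf W'v_{s'},\qquad\mathsf H=\mathsf E'\mathsf L^*\mathsf E\mathsf L\mathsf E'.
$$
We have $0\le\mathsf H\le1$, and $\varphi$ is bounded pointwise by $S^2$. For any integer $\ell\ge1$,
\begin{equation}\label{moment}
\langle\mathsf H\varphi,\varphi\rangle\le P^{-1/30}\|\varphi\|^2+P^{\ell/15}\|\mathsf H^\ell\varphi\|^2.
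\end{equation}

\begin{lemma}\label{free}
If $n_0$ is large in terms of $\ell$, then $\E_{t_1}\|\mathsf H^\ell\varphi\|^2\ll_\ell S^{10}P^{-2\ell/25}$.
\end{lemma}

The value $\mathsf H^\ell\varphi(y)$ involves only the points $y+2^ai\omega+b/(ss')$ with $|i|\le\ell S$ and $b\bmod ss'$. We label these by $(i,b)$, and regard all our operators as matrices indexed by these labels. At the label $(i,b)$ the vector $\bff$ takes the value $\bff(n(pb/(ss'))g_i)$, where
$$
g_i=n(p(y+2^ai\omega))a(1/Y)\in\Gamma(M)\backslash G.
$$
The operators $\mathsf E$ and $\mathsf E'$ preserve $i$. Their blocks $\mathsf E_i$ and $\mathsf E'_i$ are $S^{O(1)}$-Lipschitz functions of $g_i$ alone. The operator $\mathsf L$ shifts $i$ by the odd number $m/2^a$. So in computing $\mathsf H^\ell\varphi(y)$ we meet $\mathsf E'_i$ only for even $i$, and $\mathsf E_i$ only for odd $i$.

Let $\Xi$ be the square of the Hilbert--Schmidt norm of the block row of $\mathsf H^\ell$ at the label $(0,0)$. By Cauchy's inequality $\|\mathsf H^\ell\varphi(y)\|^2\ll_\ell S^7\,\Xi$. Now $\Xi$ is a sum of $S^{O(\ell)}$ products, each involving at most $6\ell$ of the $g_i$. By Lemma~\ref{multi}, its mean over $y$ and $t_1$ differs by $O(S^{O_\ell(1)}Y^{-\eta})$, for some $\eta=\eta(\ell)>0$, from its mean when the $g_i$ are independent and uniformly distributed. This error is acceptable for large $n_0$.

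In the independent model fix the $g_i$ with $i$ odd, and omit the blocks $\mathsf E'_i$ with $|i|>\ell S$. Then
$$
\|\mathsf H\|\le\Big\|\sum_{i\text{ even}}\mathsf X_i\Big\|,\qquad\mathsf X_i=\mathsf E^{1/2}\mathsf L\mathsf E'_i\mathsf L^*\mathsf E^{1/2},
$$
and the $\mathsf X_i$ are independent. We have $\mathsf E\le\mathsf B/\zeta$, and likewise for $\mathsf E'$. So \eqref{schur} gives $\E\,\mathsf E'_i\le1/(p\zeta)$. The blocks act on orthogonal subspaces, and hence $\|\sum\E\mathsf X_i\|\le1/(p\zeta)$.

The norm of $\mathsf X_i$ is at most that of the compression of $\mathsf L^*\mathsf E\mathsf L$ to the labels $(i,\cdot)$. Different $m$ are sent by $\mathsf L$ to different blocks of $\mathsf E$, so this compression is diagonal in $m$. The proof of \eqref{onerow} is valid for all values of the $g_i$, and gives $\|\mathsf X_i\|\le4/(p\zeta)$.

Thus \eqref{chernoff} applies with $\mu=4P^{-1/20}$. It shows that $\|\mathsf H\|\le P^{-1/25}$ outside an event of negligible probability. Since $\Xi\le S^2\|\mathsf H\|^{2\ell}$, the lemma follows.

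\subsection{Conclusion of the theorem}
We fixed $a_0$ in Lemma~\ref{admissible}, and $S=P^{10a_0}$. Since $2/25>1/15$, we can choose $\ell$ in terms of $a_0$ so that the last term of \eqref{moment} has mean $O(P^{-2})$. We then choose $n_0$ so large that Lemma~\ref{free} and the earlier applications of \eqref{equi} and Lemma~\ref{multi} are valid. By \eqref{rows} the mean of $\kappa|\mathcal B(v_s,v_{s'})|$ is $O(X^\varepsilon P^{-1/60})$. From \eqref{MP} and \eqref{poisson} we get
$$
\mathfrak M(\bG)\ll X^\varepsilon\big(P^{-1/120}+X^{-\delta_1}\big)
$$
for every admissible $\bG$. By Section~\ref{dual} the same bound holds for $\mathfrak M$. The numbers $a_0$, $n_0$ and $\delta_1$ are absolute, and $P$ is a fixed positive power of $X$. Lemma~\ref{reduce} and Lemma~\ref{split} now give the theorem.

\begin{thebibliography}{99}

\bibitem{B} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

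\bibitem{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. 144 (2008).

\bibitem{BL} V. Blomer and J. Li, \emph{A higher rank shifted convolution problem with applications to $L$-functions}, arXiv:2511.03294.

\bibitem{C} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, \emph{The eighth moment of Dirichlet $L$-functions II}, Duke Math. J. 173 (2024).

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. 112 (1993).

\bibitem{F} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977).

\bibitem{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.

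\bibitem{HL} G. Hu and G. L\"u, \emph{New bounds for $GL(3)\times GL(2)$ shifted convolution sums}, arXiv:2610.20182.

\bibitem{Ja} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem{JL} Y. Jiang and G. L\"u, \emph{Correlations of multiplicative functions with automorphic $L$-functions}, arXiv:2204.08215.

\bibitem{J} M. Jutila, \emph{The additive divisor problem and its analogs for Fourier coefficients of cusp forms I}, Math. Z. 223 (1996).

\bibitem{K} H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem{KS} H. Kim and F. Shahidi, \emph{Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$}, Ann. of Math. 155 (2002).

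\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).

\bibitem{L} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999).

\bibitem{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem{M1} R. Munshi, \emph{Shifted convolution sums for $GL(3)\times GL(2)$}, Duke Math. J. 162 (2013).

\bibitem{M2} R. Munshi, \emph{The circle method and bounds for $L$-functions III}, J. Amer. Math. Soc. 28 (2015).

\bibitem{P} N. Pitt, \emph{On shifted convolutions of $\zeta^3(s)$ with automorphic $L$-functions}, Duke Math. J. 77 (1995).

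\bibitem{RY} M. Radziwi\l\l\ and L. Yang, \emph{Non-vanishing of twists of $GL_4(\mathbb A_{\mathbb Q})$ $L$-functions}, preprint, 2023.

\bibitem{R} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$}, Ann. of Math. 152 (2000).

\bibitem{T} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).

\bibitem{V} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\bibitem{W} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem{Wa} M. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.

\bibitem{X} P. Xi, \emph{A shifted convolution sum for $GL(3)\times GL(2)$}, Forum Math. 30 (2018).

\end{thebibliography}

\end{document}
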